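\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\bP}{{\bf P}}
\newcommand{\bC}{{\bf C}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cF}{{\cal F}}
\newcommand{\End}{{\rm End}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defn}{Definition}
\begin{document}

\title{Chow instability of canonical, K3 and Calabi-Yau embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A smooth canonical curve is stable in the sense of Geometric Invariant Theory. This paper is about the corresponding question in higher dimensions. {\it If a complex projective manifold is embedded by its canonical system, or has trivial canonical bundle and is embedded by a complete linear system, must its Chow point be semistable?} We show that the answer is negative in both cases and in every dimension $n\geq 2$. There are four results.
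\begin{itemize}
\item In each dimension $n\geq 2$ there are infinitely many components of Hilbert schemes whose general member is a canonically embedded manifold and which contain no Chow semistable point at all (Theorem 1).
\item There are smooth, linearly normal, Chow unstable K3 surfaces in $\bP^{g}$ for $g=13,16,19,22,25$. In each dimension $n\geq 3$ there is an entire component of unstable, linearly normal Calabi-Yau manifolds (Theorem 2).
\item The instability can persist far beyond the point where the line bundle becomes very ample. For $n\geq 13$ there is an $n$-fold with very ample canonical bundle whose $m$-canonical embedding is unstable for all $m\leq n(n-11)/15$, and there is a Calabi-Yau example with the same bound (Theorem 3).
\item The slope inequality conjectured by Barja and Stoppino fails, in every fibre dimension $n\geq 2$, for fibrations with smooth total space and very ample relative canonical bundle (Theorem 4).
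\end{itemize}

The subject begins with Mumford's work on curves \cite{Mu}. For sufficiently high powers of the polarisation, stability was proved by Gieseker \cite{G} for surfaces of general type. In any dimension it follows from the theorem of Donaldson \cite{D} for manifolds with a constant scalar curvature metric and discrete automorphism group. Much less is known about one given embedding. Kempf \cite{Ke} treated complete linear systems on abelian varieties, and Morrison \cite{Mo} proved Hilbert stability for generic K3 surfaces, under an assumption on the Picard group. Recently Li \cite{Li} gave an explicit power, depending on the degree, which suffices for all smooth K3 surfaces. Theorem 2 shows that Morrison's theorem does not extend to all K3 surfaces, and Theorems 1 and 2 show that for canonical surfaces and Calabi-Yau threefolds even the generic statement is false.

The earlier examples of instability closest to ours are of two kinds. Shepherd-Barron \cite{SB} and Odaka \cite{O} gave unstable varieties with ample or numerically trivial canonical class, but these are singular, and the instability comes from Mumford's bound on the multiplicity of a point. Delcroix, Lee and Yotsutani \cite{DLY} recently found a spherical variety for which no single power works for all the asymptotically stable polarisations. That variety is rational, and the polarisation has to vary. Our manifolds are smooth and carry Kahler-Einstein metrics in the given class.

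One reason for caring about the first embedding, rather than a high power, is the theorem of Cornalba-Harris \cite{CH} and Bost \cite{B}, which converts semistability of a fibre into an inequality for a family. Barja and Stoppino \cite{BS} conjectured that a fibration $f:\cX\rightarrow C$ over a curve, with $K_{f}=K_{\cX/C}$ relatively nef and with mildly singular canonically polarised general fibre $F$ of dimension $n$, satisfies
\begin{equation}\label{slope}
K_{f}^{n+1}\ \geq\ (n+1)\,\frac{K_{F}^{n}}{p_{g}(F)}\,\deg f_{*}\cO(K_{f}).
\end{equation}
This is the inequality which semistability of the canonical image of $F$ would give. The conjecture in this generality was disproved by Hu and Zhang \cite{HZ}; see also the examples in \cite{CTV}. As far as we know the case where $K_{F}$ is very ample, which is the original setting of the Cornalba-Harris method, had remained open.

All of our results come from one elementary construction: a family of plane cubics or quartics having a section along which a line has maximal contact. Section 2 recalls the numerical criterion. Section 3 contains the construction and the two inequalities on which everything rests, and the theorems are deduced in Section 4. Two arguments about deformations are postponed to Section 5.

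\section{The numerical criterion}

\subsection{Filtrations and Chow points}

Let $X$ be a complex projective manifold of dimension $n$ and $L$ a very ample line bundle. We write line bundles additively. Put $V=H^{0}(X,L)$ and consider a filtration
$$ V=F^{0}\supset F^{1}\supset\dots\supset F^{c}\supset F^{c+1}=0. $$
Its average weight is
$$ A(F)=\frac{1}{\dim V}\sum_{j\geq 1}\dim F^{j}. $$
For large $k$ the space $V_{k}=H^{0}(X,kL)$ is a quotient of the $k$th symmetric power of $V$. Let $F^{j}V_{k}$ be the span of the products $s_{1}\cdots s_{k}$ with $s_{i}\in F^{j_{i}}$ and $\sum j_{i}\geq j$, and set
$$ A_{\infty}(F)=\lim_{k\rightarrow\infty}\ \frac{1}{k\dim V_{k}}\sum_{j\geq 1}\dim F^{j}V_{k}. $$
We use the following form of the Hilbert-Mumford criterion (\cite{Mu}, Theorem 2.9 and Proposition 2.11). {\it The limit exists, and $X\subset\bP(V^{*})$ is Chow semistable if and only if $A_{\infty}(F)\geq A(F)$ for every filtration $F$.} Mumford's weights are $c-j$ in our notation. ``Unstable'' will always mean not Chow semistable.

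\begin{defn}
The pair $(X,L)$ is totally unstable if $X\subset \bP(V^{*})$ lies on an irreducible component of the Hilbert scheme all of whose members have unstable Chow points.
\end{defn}

Semistability is a Zariski open condition. So to check the definition it is enough to find a Zariski dense set of unstable members in the component.

\subsection{The test given by a divisor}

We need only one kind of filtration. The next lemma is a version of the Chow slope criterion of Ross and Thomas \cite{RT}.

\begin{lem}
Let $\sigma\subset X$ be a prime divisor and $c$ a positive integer. Suppose that $L-c\sigma$ is nef and that
\begin{equation}\label{test}
\frac{1}{h^{0}(L)}\sum_{j=1}^{c}h^{0}(L-j\sigma)\ >\ \frac{1}{L^{n}}\int_{0}^{c}(L-t\sigma)^{n}\,dt.
\end{equation}
Then $(X,L)$ is unstable.
\end{lem}

Take $F^{j}=H^{0}(L-j\sigma)$ for $0\leq j\leq c$, so that $A(F)$ is the left hand side of (\ref{test}). Then $F^{j}V_{k}\subset H^{0}(kL-j\sigma)$, and $F^{j}V_{k}=0$ for $j>kc$. Fix a positive integer $q$ and let $k$ be a multiple of $q$. Since $h^{0}(kL-j\sigma)$ decreases with $j$,
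$$ \sum_{j\geq 1}\dim F^{j}V_{k}\ \leq\ \frac{k}{q}\sum_{i=0}^{qc-1}h^{0}\Big(kL-\frac{ki}{q}\sigma\Big). $$
The classes $L-t\sigma$ are nef for $0\leq t\leq c$. So asymptotic Riemann-Roch for nef divisors (\cite{La}, Corollary 1.4.41) gives
$$ A_{\infty}(F)\ \leq\ \frac{1}{qL^{n}}\sum_{i=0}^{qc-1}\Big(L-\frac{i}{q}\sigma\Big)^{n}. $$
Letting $q$ tend to infinity, we see that $A_{\infty}(F)$ is at most the right hand side of (\ref{test}). Hence $A_{\infty}(F)<A(F)$, which proves the Lemma.

\section{Families of plane curves with a section}

\subsection{The construction over a general base}

Fix $a\in\{3,4\}$, a projective manifold $B$ of dimension $b\geq 1$ and a very ample divisor $D$ on $B$. We use the same symbol for a divisor on $B$ and its pull-backs. Let $\pi:P\rightarrow B$ be the $\bP^{2}$-bundle with tautological class $T$ such that
$$ \pi_{*}\cO(T)=\cO\oplus\cO(D)\oplus\cO(aD). $$
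The three summands give fibre co-ordinates
$$ y\in H^{0}(T),\qquad x\in H^{0}(T-D),\qquad z\in H^{0}(T-aD). $$
If $M$ is very ample on $B$ then $T+M$ is very ample on $P$, since its direct image is a sum of very ample line bundles.

Let $X\subset P$ be a smooth divisor in the class $aT-aD$ with equation
\begin{equation}\label{eqn}
zy^{a-1}+x^{a}+\sum_{\substack{i+j\leq a\\ ai+j>a}} g_{ij}\,z^{i}x^{j}y^{a-i-j}=0,
\qquad g_{ij}\in H^{0}\big(B,(ai+j-a)D\big).
\end{equation}
For $a=3$ this is a Weierstrass equation. Smooth divisors of this form exist. For example we can take
\begin{equation}\label{simple}
zy^{a-1}+x^{a}+gz^{a}=0,
\end{equation}
where $g$ defines a smooth hypersurface in $B$. At a singular point of (\ref{simple}) with $z\neq 0$ we would have $x=y=g=dg=0$, which is impossible. At points with $z=0$ we have $x=0$ and $y\neq 0$, so the $z$-derivative does not vanish.

The locus $\sigma=\{x=z=0\}$ is a section of $\pi:X\rightarrow B$, and we identify it with $B$. For $m\geq 0$ put
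$$ \Gamma_{m}=\{\,ai+j\ :\ i\geq 0,\ \ 0\leq j<a,\ \ i+j\leq m\,\}. $$
Thus $\Gamma_{1}=\{0,1,a\}$, and $\Gamma_{m}$ contains $0,a,2a,\dots,ma$.

\begin{lem}
Let $M$ be a divisor on $B$.
\begin{enumerate}
\item On $X$ we have $T=a\sigma+aD$ and $K_{X/B}=(a-3)T+D$. On $\sigma$ we have $T|_{\sigma}=0$ and $\sigma|_{\sigma}=-D$.
\item $\pi_{*}\cO_{X}(mT+M)=\bigoplus_{\nu\in\Gamma_{m}}\cO_{B}(M+\nu D)$, and the sections vanishing to order at least $r$ along $\sigma$ are given by the summands with $\nu\geq r$.
\item For real $t$,
$$ (mT+M-t\sigma)^{b+1}=(b+1)\int_{t}^{am}(M+uD)^{b}\,du. $$
If $M$ is ample and $0\leq t\leq am$ then $mT+M-t\sigma$ is nef.
\end{enumerate}
\end{lem}

Every term of the sum in (\ref{eqn}) is $z$ times an element of the ideal $(x,z)$. So $z$ vanishes on $X$ only along $\sigma$, and near $\sigma$ the equation says that $z$ is a unit times $x^{a}$. Hence $y,x,z$ vanish along $\sigma$ to orders $0,1,a$ respectively. The statement for $z$ gives $T-aD=a\sigma$, that for $y$ gives $T|_{\sigma}=0$, and since $x$ is a local equation for $\sigma$ we get $\sigma|_{\sigma}=-D$. The formula for $K_{X/B}$ follows by adjunction from $K_{P/B}=-3T+(a+1)D$. This proves the first item.

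The equation (\ref{eqn}) is monic in $x$. So $\pi_{*}\cO_{X}(mT)$ is the direct sum of the line bundles spanned by the monomials $z^{i}x^{j}y^{m-i-j}$ with $j<a$. Such a monomial spans $\cO((ai+j)D)$ and vanishes to order $ai+j$ along $\sigma$. These orders are distinct, and a non-zero coefficient from $B$ does not vanish identically on $\sigma$, so there is no cancellation. This proves the second item.

For the third, the derivative in $t$ of the left hand side is
$$ -(b+1)\,(mT+M-t\sigma)^{b}\cdot\sigma=-(b+1)(M+tD)^{b}. $$
At $t=am$ the class is $M+amD$, which is pulled back from $B$, so both sides vanish there. This gives the formula. If $M$ is ample the class is nef for $t=0$ and for $t=am$, hence for all $t$ in between. This completes the proof.

\subsection{Two inequalities}

Now we specialise to $B=\bP^{n-1}$, with $n\geq 2$ and hyperplane class $\ell$, and take $D=\kappa\ell$. We say that the resulting $n$-fold $X$ has {\it type} $(a,\kappa)$. By Lemma 2,
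\begin{equation}\label{canon}
K_{X}=(a-3)T+(\kappa-n)\ell.
\end{equation}
For $s\geq 1$ the line bundle $L_{s}=T+s\ell$ is very ample. Write
$$ h(d)=h^{0}(\bP^{n-1},\cO(d))=\frac{1}{(n-1)!}\prod_{i=1}^{n-1}(d+i)\qquad (d\geq 0). $$

Consider first (\ref{test}) with $L=L_{s}$ and $c=a$. Put $h_{\nu}=h(s+\nu\kappa)$. By Lemma 2 the left and right hand sides are
\begin{equation}\label{AS}
A=\frac{h_{1}+ah_{a}}{h_{0}+h_{1}+h_{a}}\qquad{\rm and}\qquad
S=\frac{\int_{0}^{a}u\,(s+u\kappa)^{n-1}du}{\int_{0}^{a}(s+u\kappa)^{n-1}du}.
\end{equation}

\begin{prop}
If $1\leq s\leq\kappa-n+1$ then $S<\frac{an}{n+1}\leq A$. In particular $(X,L_{s})$ is unstable.
\end{prop}

The ratio of $(s+u\kappa)^{n-1}$ to $u^{n-1}$ is strictly decreasing in $u$. So $S$ is strictly less than the mean of $u$ on $[0,a]$ with respect to the measure $u^{n-1}du$, and this mean is $an/(n+1)$.

The inequality $A\geq an/(n+1)$ can be rearranged as
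\begin{equation}\label{need}
an\,h_{0}+\big((a-1)n-1\big)h_{1}\ \leq\ a\,h_{a}.
\end{equation}
For $1\leq i\leq n-1$ we have $s+i\leq\kappa$, and therefore
$$ \frac{s+i+\kappa}{s+i}\geq 2,\qquad \frac{s+i+a\kappa}{s+i+\kappa}\geq\frac{a+1}{2}. $$
Multiplying over $i$ gives $h_{0}\leq h_{1}/2$ and $h_{a}\geq(\frac{a+1}{2})^{n-1}h_{1}$. Thus (\ref{need}) follows from
$$ \Big(\frac{3a}{2}-1\Big)n-1\ \leq\ a\Big(\frac{a+1}{2}\Big)^{n-1}. $$
For $n=2$ this reads $6\leq 6$ if $a=3$ and $9\leq 10$ if $a=4$. When $n$ increases by one the right hand side at least doubles and the left hand side less than doubles. This proves the Proposition.

\medskip

For powers of $L_{1}$ we use $c=1$ instead. The filtration then records only whether a section vanishes on $\sigma$.

\begin{prop}
If $\kappa\geq n$ and $1\leq m\leq n(n-11)/15$ then (\ref{test}) holds for $L=mL_{1}$ and $c=1$. In particular $(X,mL_{1})$ is unstable.
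\end{prop}

Here $L=mT+m\ell$. By Lemma 2,
$$ h^{0}(L)-h^{0}(L-\sigma)=h(m),\qquad
L^{n}-\int_{0}^{1}(L-t\sigma)^{n}dt=n\,I, $$
where
$$ I=\int_{0}^{1}(1-u)(m+u\kappa)^{n-1}du. $$
So we have to show that
\begin{equation}\label{local}
\frac{h(m)}{h^{0}(L)}<\frac{n\,I}{L^{n}}.
\end{equation}
Using only the summands $\nu=a,2a,\dots,ma$, and the bound $h(d)\geq d^{n-1}/(n-1)!$, we get
$$ h^{0}(L)\ \geq\ \sum_{i=1}^{m}\frac{(m+ai\kappa)^{n-1}}{(n-1)!}\ \geq\
\frac{1}{a}\int_{0}^{am}\frac{(m+u\kappa)^{n-1}}{(n-1)!}\,du=\frac{L^{n}}{a\,n!}. $$
The inequality of the arithmetic and geometric means gives $(n-1)!\,h(m)\leq(m+n/2)^{n-1}$. Since $a\leq 4$, we see that (\ref{local}) holds if
$$ I>4\,(m+n/2)^{n-1}. $$
The measure $(1-u)du$ on $[3/4,1]$ has mass $1/32$ and barycentre $5/6$. By Jensen's inequality and the hypothesis $\kappa\geq n$,
$$ I\geq\frac{1}{32}\,(m+5n/6)^{n-1}. $$
Finally, $\log(p/q)\geq 2(p-q)/(p+q)$ for $p\geq q>0$, so
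$$ (n-1)\log\frac{m+5n/6}{m+n/2}\ \geq\ \frac{n(n-1)}{3m+2n}\ \geq\ 5. $$
The last step is exactly the hypothesis on $m$. As $e^{5}>128$, the Proposition follows.

\subsection{Deformations}

The manifolds above may look special, but apart from the case of K3 surfaces they fill out components of the Hilbert scheme on which the instability persists.

\begin{prop}
If $n\geq 3$ then the pairs in Propositions 1 and 2 are totally unstable.
\end{prop}

\begin{prop}
If $X$ is a surface of type $(4,\kappa)$ with $\kappa\geq 3$ then $(X,K_{X})$ is totally unstable.
\end{prop}

The proofs are in (5.1) and (5.2).

\section{Applications of the construction}

\subsection{Canonical and Calabi-Yau embeddings}

\begin{thm}
Let $n\geq 2$ and $\kappa>n$, and let $X$ be an $n$-fold of type $(4,\kappa)$. Then $K_{X}$ is very ample and $(X,K_{X})$ is totally unstable. The geometric genus is
$$ p_{g}=\binom{\kappa-1}{n-1}+\binom{2\kappa-1}{n-1}+\binom{5\kappa-1}{n-1}. $$
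\end{thm}

By (\ref{canon}) we have $K_{X}=L_{s}$ with $s=\kappa-n$. So the Theorem follows from Propositions 1, 3 and 4, and the formula for $p_{g}$ from Lemma 2. For surfaces the invariants are $p_{g}=8\kappa-3$ and $K^{2}=24\kappa-16$. The first example is a surface of degree $56$ in $\bP^{20}$.

\medskip

By a Calabi-Yau $n$-fold we mean a projective manifold with trivial canonical bundle and $H^{i}(\cO)=0$ for $0<i<n$.

\begin{thm}
\begin{enumerate}
\item For $g=13,16,19,22,25$ there is a smooth K3 surface in $\bP^{g}$, embedded by a complete linear system, which is unstable. One can take a general elliptic K3 surface with a section.
\item For every $n\geq 3$ there is a Calabi-Yau $n$-fold $X$ and a very ample line bundle $L$ such that $(X,L)$ is totally unstable.
\end{enumerate}
\end{thm}

Take $X$ of type $(3,n)$. Then $K_{X}$ is trivial by (\ref{canon}). We have $\pi_{*}\cO_{X}=\cO$ and, by relative duality, $R^{1}\pi_{*}\cO_{X}=\cO(-n)$. So $H^{i}(\cO_{X})=0$ for $0<i<n$. The second item now follows from Propositions 1 and 3, with $s=1$.

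If $n=2$ then $X$ is any smooth K3 surface in Weierstrass form. In this case $h^{0}(L_{s})=3s+11$, and (\ref{AS}) gives
$$ A=\frac{4s+24}{3s+11},\qquad S=\frac{3s+12}{2s+6},\qquad
A-S=\frac{12+3s-s^{2}}{(3s+11)(2s+6)}. $$
This is positive for $1\leq s\leq 5$. So Lemma 1 gives the first item, with $g=3s+10$.

\medskip

These K3 surfaces depend on $18$ parameters, so the unstable surfaces include a divisor in the moduli space. For $g=19$ the line bundle is $3(\sigma+3\ell)$. Thus the cube of an ample line bundle on a smooth K3 surface can be unstable. For $n=3$ the example is a threefold of degree $333$ in $\bP^{83}$.

\begin{thm}
Let $n\geq 13$. There is an $n$-fold $X$ with $K_{X}$ very ample, and a Calabi-Yau $n$-fold $Y$ with a very ample line bundle $L$, such that $(X,mK_{X})$ and $(Y,mL)$ are totally unstable for every $m$ with
$$ 1\leq m\leq \frac{n(n-11)}{15}. $$
\end{thm}

Take $X$ of type $(4,n+1)$, so that $K_{X}=L_{1}$, and take $Y$ of type $(3,n)$ with $L=L_{1}$. Then apply Propositions 2 and 3.

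\subsection{The slope inequality}

\begin{thm}
For every $n\geq 2$ there is a projective manifold $\cX$ of dimension $n+1$ and a flat map $f:\cX\rightarrow\bP^{1}$ with the following properties. The bundle $K_{f}$ is very ample, every fibre is a normal variety with Gorenstein canonical singularities, and for a general fibre $F$
$$ K_{f}^{n+1}\ <\ (n+1)\,\frac{K_{F}^{n}}{p_{g}(F)}\,\deg f_{*}\cO(K_{f}). $$
\end{thm}

Fix $\kappa>n$ and put $s=\kappa-n$. We use the construction of (3.1) with
$$ a=4,\qquad B=\bP^{n-1}\times\bP^{1},\qquad D=\kappa\ell+\phi, $$
where $\phi$ is the class of a point in $\bP^{1}$. Let $\cX$ be given by (\ref{simple}) for a general $g\in H^{0}(12D)$, and let $f$ be the projection to $\bP^{1}$. The general fibre $F$ has type $(4,\kappa)$.

The section $g$ defines a general rational curve of degree $12$ in the space of hypersurfaces of degree $12\kappa$ in $\bP^{n-1}$. The hypersurfaces which are neither smooth nor one-nodal form a set of codimension at least two, which this curve avoids. So every singular point of a fibre of $f$ has the form
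$$ x^{4}+y^{3}+t_{1}^{2}+\dots+t_{n-1}^{2}=0. $$
This is the $E_{6}$ singularity, which is canonical.

By Lemma 2 we have $K_{f}=T+s\ell+\phi$, which is very ample, and
$$ f_{*}\cO(K_{f})=\bigoplus_{\nu\in\{0,1,4\}}\cO_{\bP^{1}}(1+\nu)^{\oplus h_{\nu}}. $$
The same Lemma gives
$$ K_{f}^{n+1}=(n+1)\,n\int_{0}^{4}(1+u)(s+u\kappa)^{n-1}du,\qquad
K_{F}^{n}=n\int_{0}^{4}(s+u\kappa)^{n-1}du. $$
In the notation of (\ref{AS}), therefore,
$$ \frac{K_{f}^{n+1}}{(n+1)K_{F}^{n}}=1+S,\qquad
\frac{\deg f_{*}\cO(K_{f})}{p_{g}(F)}=1+A. $$
By Proposition 1 we have $S<A$, and the Theorem is proved.

\medskip

For example, if $n=2$ and $\kappa=3$ then $K_{F}^{2}=56$, $p_{g}(F)=21$ and the direct image has degree $82$. The right hand side of (\ref{slope}) is $656$, whereas $K_{f}^{3}=600$.

\subsection{Further remarks}

\begin{enumerate}
\item {\bf Effective bounds}

Let $m(n)$ be the least integer, or $\infty$ if there is none, such that $mK_{X}$ gives a semistable embedding for every canonically polarised $n$-dimensional manifold $X$ and every $m\geq m(n)$. Theorem 3 says that $m(n)>n(n-11)/15$. So there is no bound for stability which is linear in the dimension, of the kind that Fujita's conjecture predicts for very ampleness. We prove no upper bound here, and we do not claim that the quadratic order is sharp. Nor do we claim that Theorem 2 lists all unstable K3 surfaces.

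\item {\bf Balanced metrics}

By Zhang's theorem \cite{Z}, an embedding which can be balanced is Chow semistable. So the line bundles in Theorems 1--3 have no balanced metrics. In the examples of Theorem 3, the balanced approximation to the Kahler-Einstein metric given by \cite{D} cannot begin until the level exceeds $n(n-11)/15$.

\item {\bf Comparison with singular examples}

The section $\sigma$ can be contracted to a quotient singularity of multiplicity $\kappa^{n-1}$. For $\kappa\geq n$ and $n$ large this exceeds Mumford's bound $(n+1)!$, which is the mechanism used in \cite{SB} and \cite{O}. Proposition 2 is a counterpart of that phenomenon on the resolution, at a finite level. Proposition 1 has a different source: no section of $L_{s}$ vanishes along $\sigma$ to an order strictly between $1$ and $a$.
\end{enumerate}

\section{Proofs of the deformation statements}

\subsection{Proof of Proposition 3}

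Let $(X,L)$ be one of the pairs in question, with the corresponding value of $c$, and put $N=h^{0}(L)$. Suppose that some component of the Hilbert scheme through $X$ has a semistable member. Then the semistable members are Zariski open and dense in that component. So there is a holomorphic arc through $X$ in the component all of whose other points are semistable. After shrinking the disc, this gives a smooth family $\cX\subset\bP^{N-1}\times\Delta$ with central fibre $X$. Write $L_{\tau}$ for the hyperplane bundle on the fibre $X_{\tau}$. We will get a contradiction by applying Lemma 1 to $X_{\tau}$ for small $\tau$.

For small $\tau$ the fibre $X_{\tau}$ lies in no hyperplane, and $h^{0}(L_{\tau})\leq N$ by semicontinuity. So $X_{\tau}$ is embedded by a complete linear system and $h^{0}(L_{\tau})=N$. Kodaira's stability theorem \cite{Ko} says that a compact submanifold extends over any small deformation of the ambient manifold if $H^{1}$ of its normal bundle vanishes. This applies to $\sigma$, because $H^{1}(\bP^{n-1},\cO(-\kappa))=0$ for $n\geq 3$. Thus we have a smooth family of divisors $\sigma_{\tau}\subset X_{\tau}$.

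Next we extend the fibration. By relative duality $R^{1}\pi_{*}\cO_{X}$ is $\cO(-\kappa)$ if $a=3$ and $\cO(-\kappa)\oplus\cO(-2\kappa)\oplus\cO(-5\kappa)$ if $a=4$. Since $\kappa\geq n\geq 3$, the Leray spectral sequence gives
$$ H^{1}(X,\cO)=H^{1}(X,\ell)=0. $$
Write $L=mT+s'\ell$, so that $L-am\sigma=d\ell$ with $d=s'+am\kappa>0$. Regard $c_{1}(\ell)$ as a class in $H^{2}(\cX,\bZ)=H^{2}(X,\bZ)$. Both $L$ and $\sigma$ extend over $\cX$, so the image of this class in the vector space $H^{2}(\cX,\cO)$ is killed by $d$, and hence is zero. It is therefore the class of a line bundle on $\cX$, with restrictions $\ell_{\tau}$. As $H^{1}(X_{\tau},\cO)=0$, a line bundle on a fibre is determined by its Chern class. Hence $\ell_{0}=\ell$ and
$$ L_{\tau}-am\sigma_{\tau}=d\ell_{\tau}. $$
Because $H^{1}(X,\ell)=0$, the sections of $\ell$ extend. For small $\tau$ they define a surjective map $X_{\tau}\rightarrow\bP^{n-1}$, since having no base points and having maximal rank somewhere are open conditions. So $\ell_{\tau}$ is nef and $h^{0}(d\ell_{\tau})\geq h(d)$. In particular $L_{\tau}-c\sigma_{\tau}$ is nef, as $c\leq am$.

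The right hand side of (\ref{test}) is made of intersection numbers and does not depend on $\tau$. It remains to see that the terms on the left do not decrease. By semicontinuity on $\sigma_{\tau}$,
$$ h^{0}(L_{\tau}-\sigma_{\tau})\ \geq\ N-h^{0}(\sigma_{\tau},L_{\tau})\ \geq\ N-h(s')=h^{0}(L-\sigma). $$
This is all that is needed for Proposition 2. In the case of Proposition 1 we have $m=1$, and for $2\leq j\leq a$
$$ h^{0}(L_{\tau}-j\sigma_{\tau})\ \geq\ h^{0}(d\ell_{\tau})\ \geq\ h(d)=h^{0}(L-j\sigma). $$
So (\ref{test}) holds on $X_{\tau}$, which is therefore unstable. This is the required contradiction.

\subsection{Proof of Proposition 4}

For surfaces $H^{1}$ of the normal bundle of $\sigma$ is not zero, and we count parameters instead. Our surfaces satisfy $K^{2}=3p_{g}-7$. We use two classical facts.
\begin{itemize}
\item A canonically embedded surface with $K^{2}=3p_{g}-7$ and $p_{g}\geq 5$ lies on an irreducible threefold of minimal degree in $\bP^{p_{g}-1}$ (Castelnuovo; see \cite{H}, \cite{AK}).
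\item Threefolds of minimal degree in a given projective space all have the same Hilbert function and are cut out by quadrics. The smooth ones of degree at least $3$ are rational normal scrolls \cite{EH}.
\end{itemize}
The description of such surfaces by relative quartics, used below, is studied in detail by Ashikaga and Konno \cite{AK}.

Put $d=8\kappa-6$. The system $|T+(\kappa-2)\ell|$ embeds $P$ as a smooth scroll $W\subset\bP^{d+2}$ of degree $d$ and type
$$ e^{0}=(5\kappa-2,\ 2\kappa-2,\ \kappa-2), $$
and restricts to the canonical embedding of $X$. A quadric containing $X$ contains a quartic curve in each plane of $W$, and so contains $W$. Thus $X$ and $W$ lie on the same quadrics, and $X$ determines $W$.

Let $X'$ be a point of the Hilbert scheme close to $X$. Since $H^{1}(\cO_{X})=0$, it is again a smooth canonically embedded surface with the same invariants, and so lies on a threefold $W'$ of minimal degree. We claim that $W'$ is smooth. If not, we could find $X_{i}\rightarrow X$ lying on singular threefolds $W_{i}$ of minimal degree. After passing to a subsequence, the $W_{i}$ converge to a scheme $W_{\infty}\supset X$ and the spaces of quadrics through them converge to a space $Q$. The quadrics in $Q$ contain $X$. Comparing dimensions, $Q$ is the space of all quadrics through $W$. Hence $W_{\infty}\subset W$, and these schemes are equal because they have the same Hilbert polynomial. This is impossible since smoothness is an open condition.

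So $W'$ is the scroll of a bundle $E=\cO(e_{1})\oplus\cO(e_{2})\oplus\cO(e_{3})$ on $\bP^{1}$, with $e_{1}\geq e_{2}\geq e_{3}\geq 1$ and $\sum e_{i}=d$. Let $H$ be its hyperplane class and $\ell$ the class of a plane. Then $K_{W'}=-3H+(d-2)\ell$. The classes $H$ and $\ell$ are numerically independent on $X'$, so adjunction and the equation $K_{X'}=H$ show that $X'$ lies in the class
$$ \Lambda=4H-(d-2)\ell. $$
Let $\cF_{e}$ be the set of smooth surfaces in $\bP^{d+2}$ which lie in this class on some scroll of type $e$. It is constructible, and irreducible if it is not empty. The projective automorphism group of the scroll has dimension $2+h^{0}(\End E)=11+h^{1}(\End E)$. Also $h^{0}(\Lambda)=\chi(\Lambda)+h^{1}(\Lambda)$, and $\chi(\Lambda)$ depends only on $d$. Hence
$$ \dim\cF_{e}\ \leq\ C+\epsilon(e),\qquad \epsilon(e)=h^{1}(\Lambda)-h^{1}(\End E), $$
where $C=\dim PGL(d+3)+\chi(\Lambda)-12$ depends only on $d$. Equality holds for $e=e^{0}$, because the surface determines the scroll.

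We show that $\epsilon(e)\leq\epsilon(e^{0})$ whenever $\cF_{e}$ is not empty. In fibre co-ordinates $x_{1},x_{2},x_{3}$, the coefficient of a quartic monomial $x^{\alpha}$ in the equation of $X'$ has degree $\alpha\cdot e-d+2$. Put
$$ u=d-2-4e_{3},\qquad \delta=e_{2}-e_{3}. $$
The coefficient of $x_{2}^{4}$ has degree $4\delta-u$. If this were negative, $X'$ would contain the divisor $x_{1}=0$. The coefficient of $x_{1}x_{3}^{3}$ has degree $e_{1}-e_{3}-u$. If this were negative, $X'$ would be singular along the curve $x_{1}=x_{2}=0$. So
$$ \delta\geq u/4,\qquad e_{1}-e_{3}\geq u. $$
Substituting in $d=3e_{3}+\delta+(e_{1}-e_{3})$ gives $u\leq(d+6)/2=4\kappa$. The monomials containing $x_{1}$ all have coefficients of non-negative degree, so
$$ h^{1}(\Lambda)=\sum_{j=0}^{3}\max(u-j\delta-1,0), $$
while
$$ h^{1}(\End E)=\sum_{i<j}\max(e_{i}-e_{j}-1,0)\ \geq\ 2(e_{1}-e_{3})-3\ \geq\ 2u-3. $$
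If $u\geq 4$ then $h^{1}(\Lambda)\leq 5u/2-4$, and therefore
$$ \epsilon(e)\leq u/2-1\leq 2\kappa-1. $$
If $u\leq 0$ then $h^{1}(\Lambda)=0$. If $1\leq u\leq 3$ then $\delta\geq 1$ and $h^{1}(\Lambda)\leq 3$. In both of these cases $\epsilon(e)<2\kappa-1$. For $e^{0}$ we have $u=4\kappa$ and $\delta=\kappa$, so
$$ \epsilon(e^{0})=(10\kappa-4)-(8\kappa-3)=2\kappa-1. $$
This proves the claim.

Now let $\cH$ be an irreducible component of the Hilbert scheme containing $\cF_{e^{0}}$. A neighbourhood of $X$ in $\cH$ is covered by finitely many sets $\cF_{e}$, none of dimension greater than $\dim\cF_{e^{0}}$. So $\cF_{e^{0}}$ is dense in $\cH$.

Finally, on the scroll $W$ every member of $|\Lambda|$ has an equation of the shape (\ref{eqn}), except that $zy^{3}$ and $x^{4}$ have arbitrary constant coefficients. For a smooth member neither constant vanishes, by the two observations above, and rescaling the co-ordinates makes both equal to $1$. So every member of $\cF_{e^{0}}$ has type $(4,\kappa)$ and is unstable by Proposition 1. Hence every member of $\cH$ is unstable, as required.

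\end{document}
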